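\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\CP}{{\mathbb C}P}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Higher connectedness of spaces of symplectic embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
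\maketitle

\begin{abstract}
For any number of balls of any sizes, we compute the exact connectivity of the map which sends a symplectic packing of $\CP^2$ to its centres. For at most six balls we identify the whole homotopy type of the packing space with that of an explicit algebraic variety. For ten or more balls this is impossible in general, since the fundamental group can be infinitely generated. The main tool is a Nakai--Moishezon criterion for tamed almost complex structures.
\end{abstract}

\section{Introduction}

Let $V=\CP^2$ carry the Fubini--Study form $\sigma$, scaled so that a line has area $1$. Let $B(c)\subset(\C^2,\omega_0)$ be the closed ball of capacity $c$, that is, of radius $\sqrt{c/\pi}$. Given $c=(c_1\ge\dots\ge c_N>0)$, write $\Emb(c)$ for the space of symplectic embeddings $\coprod B(c_i)\to V$ with the $C^\infty$ topology, and put
$$\cE(c)=\Emb(c)/U(2)^N .$$
This quotient is weakly equivalent to the space of unparametrized packings \cite[\S2.2]{AKP1}. Taking centres maps it to the space $\cC_N$ of ordered $N$-tuples of distinct points of $V$.

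Biran \cite{Bi} proved that $\Emb(c)$ is connected for $3\le N\le6$ equal balls. Our subject is the higher homotopy of these spaces. The closest earlier results are the following.
\begin{itemize}
\item McDuff \cite{M1} extended connectedness to all $N$ and $c$.
\item The homotopy type of $\cE(c)$ was found by Pinsonnault \cite{P} for $N\le2$, and by Anjos, K\k{e}dra and Pinsonnault \cite{AKP1} for $N=3,4$. The latter conjectured that for $N\le 8$ it is that of a union of algebraic strata of $\cC_N$.
\item The same authors \cite{AKP2} recently showed that $\cE(c)\simeq\cC_N$ when $\sum c_i<1$. They also studied wall crossing for $N=9$, and gave examples with $N\geq5$ which are not simply connected.
\item Evans \cite{Ev} computed the symplectomorphism groups of the monotone blow-ups of $V$ at $3$, $4$ and $5$ points. Li, Li and Wu \cite{LLW} computed the symplectic Torelli groups of positive rational surfaces of types $A$ and $D$. They left open type $E$, whose first case is the monotone cubic surface.
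\end{itemize}

We determine, for every $N$ and $c$, the range of degrees in which balls behave like points. We prove the conjecture of \cite{AKP1} for $N=5,6$, and we show that its extension to any $N\ge10$ is false. The conjecture remains open for $N=7,8$.

The study of packings through spaces of almost complex structures goes back to \cite{M2,LP}. In that scheme we replace inflation by a duality argument with positive currents, which works for every tamed structure and any number of blow-ups. For ten balls we combine two known ideas. Tori of square $-1$ produce loops of symplectic forms (Shevchishin--Smirnov \cite{SS}), and braiding produces non-isotopic symplectic tori (Fintushel--Stern \cite{FS}; see also \cite{EP}). We tell the tori apart by the fundamental group of the complement, as is done for plane curves in \cite{ADK}.

\medskip\noindent{\bf Conventions.}
We always assume the volume inequality $\sum c_i^2<1$, and we put $c_i=0$ for $i>N$. Homology and cohomology are identified by Poincar\'e duality. Weak equivalences are tested on smooth compact families, and the word ``near'' is meant uniformly in such a family. Embeddings of closed balls are treated as germs along the balls, which does not affect weak homotopy types. The letter $M$ stands for various positive constants.

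\section{Statement of the main results}

\subsection{Connectivity of spaces of symplectic embeddings}

A map is {\em $n$-connected} if it is bijective on $\pi_j$ for $j<n$ and surjective on $\pi_n$. It is {\em exactly} $n$-connected if, in addition, it is not $(n+1)$-connected.

\begin{thm}\label{t:conn}
Suppose that $\Emb(c)\neq\emptyset$ and $\sum c_i\ge1$. Let $k$ be the least integer with $c_1+\dots+c_k\ge1$. Then the centre map $\cE(c)\to\cC_N$ is\\
1) exactly $(2k-5)$-connected, if $c_1+\dots+c_{10}<3$;\\
2) exactly $1$-connected, if $c_1+\dots+c_{10}\ge3$.
\end{thm}

The second case can occur only when $k\le4$. The answer does not depend on how much of the volume is filled.

\begin{cor}\label{c:equal}
Suppose that $N$ balls of equal capacity $c\ge1/N$ embed in $V$. Then the centre map is exactly $(2\lceil1/c\rceil-5)$-connected, unless $N\in\{10,11\}$ and $c\ge3/10$, in which case it is exactly $1$-connected. If $N=9$ or $N\ge12$, then for every $c<1/\sqrt N$
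$$\pi_1\cE=0,\qquad \pi_2\cE\cong\Z^N,\qquad \pi_1\Emb\cong(\Z/3)^N .$$
\end{cor}

\subsection{The full homotopy type}

Let $\cJ$ be the contractible space of $\sigma$-tame almost complex structures on $V$, and let $\cZ=\cJ\times\cC_N$. By a {\em $J$-curve} we mean a closed irreducible $J$-holomorphic curve. Let $(J,p)\in\cZ$. A $J$-curve of degree $d$, with multiplicity $m_i$ at $p_i$, is called {\em obstructive} if
$$\sum c_im_i\ge d .$$
Let $\cU(c)\subset\cZ$ be the set of pairs with no obstructive curve. Let $\cK(c)\subset\cC_N$ be its slice at the standard structure $J_{std}$. The degrees of obstructive curves are bounded (see Lemma \ref{l:open}), so $\cK(c)$ is Zariski open.

\begin{thm}\label{t:model}
For all $N$ and $c$, the spaces $\cE(c)$ and $\cU(c)$ are weakly equivalent, through $PU(3)$-equivariant maps which commute with the projections to $\cC_N$.
\end{thm}

\begin{thm}\label{t:six}
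If $N\le6$, then $\cE(c)$ is weakly equivalent to $\cK(c)$. This is the space of configurations in which the points on any line have total capacity $<1$, and the points on any smooth conic have total capacity $<2$.
\end{thm}

\begin{cor}\label{c:cubic}
Let $X$ be the monotone blow-up of $V$ at six points, and let $\Symp_h(X)$ be its group of homologically trivial symplectomorphisms. Let $\cM$ be the moduli space of marked smooth cubic surfaces. Then $B\Symp_h(X)\simeq\cM$. In particular $\pi_0\Symp_h(X)\cong\pi_1\cM$, and the components of $\Symp_h(X)$ are weakly contractible.
\end{cor}

It is natural to hope that $\cE(c)\simeq\cK(c)$ for every $N$. This is false.

\begin{thm}\label{t:ten}
Let $N\ge10$. Suppose that $\Emb(c)\ne\emptyset$ and $3(c_1+\dots+c_9)+c_{10}\ge9$. Then $\pi_1\cE(c)$ and $\pi_1\Emb(c)$ surject onto $\bigoplus_1^\infty\Z/2$. Hence neither space has the weak homotopy type of a finite complex or of an algebraic variety.
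\end{thm}

The hypotheses hold for nine balls of capacity $0.33$ and one of capacity $0.1$, together with any number of sufficiently small balls. They also hold for all nearby capacities. The proofs of these results are in Sections \ref{s:model} and \ref{s:proofs}.

\section{Symplectic embeddings of balls and blow-ups}

\subsection{Flat pairs}

For a curve as above we write $S=\sum m_i$ and $Q=\sum m_i^2$. Adjunction and positivity of intersections \cite[Appendix E]{MS} give
\begin{equation}\label{e:adj}
Q-S\le(d-1)(d-2),\qquad m_i\le d .
\end{equation}
If the curve is obstructive, then Cauchy--Schwarz gives $d^2\le Q\sum c_i^2$. In particular
\begin{equation}\label{e:neg}
Q\ge d^2+1 .
\end{equation}

\begin{lem}\label{l:open}
Let $(J_n,p^n)\in\cZ\setminus\cU(c)$. Suppose that $p^n\to p\in\cC_N$, and that $J_n\to J\in\cJ$ in $C^0$ with uniformly bounded first derivatives. Then $(J,p)\notin\cU(c)$. In particular $\cU(c)$ is open.
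\end{lem}

\begin{proof}
An obstructive curve satisfies $Q-\sqrt{NQ}\le Q-S\le d^2\le Q\sum c_i^2$. This bounds $Q$, $d$ and the genus. So we may choose obstructive $J_n$-curves $C_n$ with fixed $d$ and $m_i$. Gromov compactness holds for $C^0$-convergent structures \cite{IS}. Hence a subsequence converges, as currents, to a sum $C$ of $J$-curves of total degree $d$.

Take convergent charts centred at $p_i^n$ in which $J_n$ is standard at the origin. The monotonicity formula gives
$$\int_{C_n\cap\{|z|<\rho\}}\omega_0\ \ge\ (1-M\rho)\,m_i\,\pi\rho^2 ,$$
where $M$ depends only on the bound for the derivatives of $J_n$. Passing to the limit, $C$ has multiplicity at least $m_i$ at $p_i$. So one of its components is obstructive.
\end{proof}

A {\em flat chart} for $J$ is a germ at $0\in\C^2$ of a $J$-holomorphic embedding into $V$. We call $(J,p)$ {\em flat} if there is a flat chart centred at each $p_i$. We identify $\cJ$ with a convex set by the Cayley transform based at $J_{std}$.

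\begin{lem}\label{l:flat}
Let $(J_s,p_s)$ be a compact family in $\cZ$. Let $\psi_s$ be a family of charts at the points of $p_s$, whose derivatives at $0$ are complex linear. Then the family can be deformed, keeping $p_s$ fixed, until the charts $\psi_s$ are flat. The deformation may be taken stationary on a given compact subfamily where they are already flat. A given compact subfamily lying in $\cU(c)$ may be kept in $\cU(c)$.
\end{lem}

\begin{proof}
Interpolate between $J_s$ and $(\psi_s)_*i$, using a cutoff function $\chi(|z|/\eps)$. The two structures differ by $O(|z|)$. So the change is $O(\eps)$ in $C^0$, and its first derivatives are bounded independently of $\eps$. Apply Lemma \ref{l:open} with $\eps\to0$.
\end{proof}

A flat pair has a complex blow-up $(X,\bar J)$, and $\bar J$ is tamed by a symplectic form of class $L-\eps\sum E_i$ for small $\eps>0$ \cite{MP}. Here $L$ is the class of a line and the $E_i$ are the exceptional classes. Put
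$$a(c)=L-\sum c_iE_i .$$
The $\bar J$-curves are the exceptional divisors and the strict transforms of $J$-curves. Therefore a flat pair lies in $\cU(c)$ if and only if $a(c)$ is positive on all $\bar J$-curves.

\subsection{Blowing down}

Let $J\in\cJ$, and let $\varphi:\coprod B(c_i)\to V$ be a $J$-holomorphic embedding. Let $\Omega(J,\varphi)$ be the set of symplectic forms $\omega$ of class $[\sigma]$ which tame $J$ and satisfy $\varphi^*\omega=\omega_0$ near the balls. This set is convex. Write $\varphi^t(z)=\varphi(tz)$. The next lemma is a version of the blow-down construction of \cite{MP}.

\begin{lem}\label{l:down}
1) If $\Omega(J,\varphi)\neq\emptyset$, then $(J,\varphi(0))\in\cU(c)$, and $\Omega(J,\varphi^t)\ne\emptyset$ for $0<t\le1$.\\
2) Let $\psi$ be flat charts for $(J,p)$. If $a(c)$ contains a symplectic form taming $\bar J$, then $\Omega(J,\psi^t)\ne\emptyset$ for all small $t$.\\
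3) In a family $(J_s,\varphi_s)$, every element of $\Omega(J_{s_0},\varphi_{s_0})$ extends to a smooth local section of the sets $\Omega(J_s,\varphi_s)$.
\end{lem}

\begin{proof}
Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A $U(2)$-invariant K\"ahler form on a ball is determined by the area $h(\rho)$ of a complex disc of radius $\rho$ about $0$. Any smooth function of $\rho^2$ which vanishes at $0$ and has positive derivative occurs in this way. This gives the following observation.
\begin{quote}
$(*)$ Suppose that $h(\rho_0)>c_i$, and that $tB(c_i)$ lies in the open ball of radius $\rho_0$. Then the form can be changed inside that ball, remaining K\"ahler, so that it equals $t^{-2}\omega_0$ near $tB(c_i)$.
\end{quote}

1) By Lelong's inequality, a $J$-curve has area at least $c_im_i$ in the $i$-th ball. It also has positive area outside the balls, so it is not obstructive. The second statement is $(*)$, applied to slightly larger balls.

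2) The set of taming classes is open. So there is a taming form $\Omega$ of class $a(c')$, with $c'_i>c_i$ for all $i$. We work near one exceptional divisor $E$, with its holomorphic projection $\mathrm{pr}$ onto $E$, and drop the index $i$. The form
$$\tau=\mathrm{pr}^*(\Omega|_E)+dd^c|z|^2$$
is K\"ahler near $E$, and $\Omega-\tau$ restricts to zero on $E$. So $\Omega-\tau=d\lambda$ with $|\lambda|\le M|z|$. Choose a cutoff $\chi(|z|)$, equal to $1$ near $E$, with $|z||\chi'|$ very small. Then
$$\Omega-d(\chi\lambda)=(1-\chi)\Omega+\chi\tau-d\chi\wedge\lambda$$
still tames $\bar J$. We may thus assume that on some punctured ball $0<|z|\le\rho$ we have
$$\Omega=dd^cv,\qquad v=c'\log|z|^2+u\circ\mathrm{pr}+|z|^2,\qquad u\in C^\infty(E).$$

Fix $c<c''<c'$, and put $w=c''\log(|z|^2+\eps^2)-M$. Take $M$ so large that $w<v-1$ near $|z|=\rho$ for all $\eps\le1$. Since $c''<c'$, there is $\rho_0>0$, independent of $\eps$, such that $w>v+1$ on $0<|z|\le\rho_0$. Replace $v$ by a regularized maximum of $v$ and $w$. Doing this at each point gives a smooth $J$-taming form of class $[\sigma]$ on $V$. It is $U(2)$-invariant on $|z|\le\rho_0$, with $h(\rho_0)=c''\rho_0^2/(\rho_0^2+\eps^2)$. This exceeds $c$ for small $\eps$, and $(*)$ applies.

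3) Push the form forward by diffeomorphisms, close to the identity, which carry $\varphi_{s_0}$ to $\varphi_s$. Tameness is an open condition.
\end{proof}

\section{Pseudo-holomorphic curves}

\subsection{Curves in generic families}

Let $C$ be a curve in a blow-up $X$, and let $g$ be the genus of its normalization. Its {\em index} is $2(g-1-K_X\cdot C)$. We use the standard transversality theorem for simple curves \cite{MS,W}, in the following form.

A $j$-parameter family of flat pairs can be made {\em generic} by a $C^\infty$-small perturbation supported away from the centres. Generic means the following, in the blow-up at any subset of the centres. The parametrized moduli space of any finite collection of distinct non-exceptional curves is a manifold, of dimension $j$ plus the sum of their indices. Generic boundary values may be kept fixed.

By adjunction, the strict transform of a $J$-curve has index at most $-\nu$, where
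$$\nu=K_X\cdot C-C^2=Q+S-d(d+3).$$
Note that $\nu$ is even. Let $k$ be as in Theorem \ref{t:conn}, with $k=\infty$ if $\sum c_i<1$.

\begin{lem}\label{l:codim}
If $k=\infty$, there are no obstructive curves. Otherwise every obstructive curve of a flat pair satisfies:\\
1) $\nu\ge2$, if $k\ge4$ or $\cU(c)\neq\emptyset$;\\
2) $\nu\ge2k-4$, if $k\ge4$ and $c_1+\dots+c_{10}<3$.
\end{lem}

\begin{proof}
We use the elementary implication
\begin{equation}\label{e:lp}
0\le n_i\le e,\quad \sum n_i\le je\quad\Longrightarrow\quad\sum c_in_i\le e(c_1+\dots+c_j).
\end{equation}
Since $m_i\le d$, it settles the case $k=\infty$. For finite $k$ it shows that $S\ge d(k-1)+1$. Combining this with (\ref{e:neg}), and with $Q\ge S$, we get
$$\nu\ge d(k-4)+2,\qquad \nu\ge 2dk-5d-d^2+2 .$$
The first inequality proves 1) when $k\ge4$. Suppose that $k\ge5$. For $d=1,2,3$ the second inequality gives $\nu\ge2k-4$, $4k-12$, $6k-22$ respectively. For $d\ge4$ the first gives $\nu\ge4k-14$. All these bounds are at least $2k-4$.

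Now let $k=4$, and suppose that $\nu=2$. Then $S=3d+1$ and $Q=d^2+1$. Since $Q-S=d^2-3d\ge0$, we have $d\ge3$. Also $m_i(m_i-1)\le d^2-3d$, so $m_i\le d-2$. At least ten of the $m_i$ are nonzero, because $S^2>9Q$. At most ten are equal to $d-2$, because $11(d-2)>S$. Subtract $1$ from the ten largest. This leaves numbers $0\le n_i\le d-3$ with sum $3(d-3)$. By (\ref{e:lp}),
$$\sum c_im_i\le(c_1+\dots+c_{10})+(d-3)(c_1+c_2+c_3)<d,$$
so the curve is not obstructive. This proves 2).

Finally, suppose that $\cU(c)\ne\emptyset$. We have $C^2\le-1$ by (\ref{e:neg}), and $\nu\ge-2C^2-2$ by adjunction. So $\nu\le0$ only if $C$ is an embedded sphere of square $-1$. The class of such a sphere has Gromov--Witten invariant $1$, so it is a sum of classes of curves for every flat pair. If $a(c)\cdot C\le0$, every flat pair therefore has an obstructive curve. By Lemma \ref{l:flat} this contradicts $\cU(c)\neq\emptyset$.
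\end{proof}

\begin{cor}\label{c:gen}
Suppose that all obstructive curves of flat pairs have $\nu\ge\nu_0$. Then generic families with fewer than $\nu_0$ parameters lie in $\cU(c)$, and the pair $(\cZ,\cU(c))$ is $(\nu_0-1)$-connected.
\end{cor}

\begin{proof}
The relevant moduli spaces have negative dimension. A disc with boundary in $\cU(c)$ can be made flat by Lemma \ref{l:flat}, and then generic, while its boundary stays in $\cU(c)$.
\end{proof}

In particular $\cU(c)\neq\emptyset$ whenever $k\ge4$. With Theorem \ref{t:model}, this justifies the example given after Theorem \ref{t:ten}.

\subsection{A substitute for inflation}

In this subsection $X$ is a blow-up of $\CP^2$, and $J$ is any almost complex structure on $X$ tamed by a symplectic form $\Omega$.

\begin{prop}\label{p:NM}
Let $a\in H^2(X;{\mathbb R})$ satisfy $a^2>0$, $a\cdot[\Omega]>0$, and $a\cdot C>0$ for every $J$-curve $C$. Then $a$ contains a symplectic form taming $J$.
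\end{prop}

For integrable $J$ this is the criterion of Buchdahl and Lamari \cite{Bu,La}. For at most nine blow-ups it is due to Zhang \cite{Z}.

Fix a Hermitian metric. A {\em positive current} is a functional
$$T(\alpha)=\int\alpha(v,Jv)\,d\mu(v)$$
on $2$-forms, where $\mu$ is a finite positive measure on the unit tangent bundle. For $A\subset X$, we write $\mu(A)$ for the measure of the set of vectors based in $A$. We quote two results.
\begin{itemize}
\item[(A)] A class $b$ contains a closed form taming $J$ if and only if $b\cdot T>0$ for every nonzero closed positive current $T$ (Sullivan \cite[Theorem I.7]{Su}).
\item[(B)] If $B$ is an integral class with $B^2>0$ and $B\cdot[\Omega]>0$, then some positive multiple of $B$ is a sum of classes of $J$-curves. This is the usual consequence of wall crossing, Taubes' theorem and Gromov compactness \cite{T1,LL,M1}.
\end{itemize}

An angular estimate like (\ref{e:ang}) below appears, in a more general setting, in \cite{OA}. The closedness of the restriction of a closed positive current to a $J$-analytic set is due to Elkhadhra \cite{El}. We give a direct proof of what we need.

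\begin{lem}\label{l:siu}
Let $T$ be a closed positive current and $C$ a $J$-curve, with $T\cdot C<0$. Then $T=\lambda[C]+T'$, where $\lambda>0$ and $T'$ is closed and positive.
\end{lem}

\begin{proof}
Choose a unitary connection $D$ on $TX$. Take the Mathai--Quillen Thom form \cite{MQ}, pulled back radially so that it is supported in the unit disc bundle. At $\xi\in TX$ it equals $f(|\xi|)\,\mathrm{vol}(D\xi)$ plus curvature terms, each containing at most two factors $D\xi$. Here $f>0$ on $[0,1)$. Shrink this form by a factor $\eps$, and transport it to $X\times X$ by $(x,\xi)\mapsto(x,\exp_x\xi)$. We obtain a closed form $\Phi_\eps$, dual to the diagonal, and supported where $\dist(x,y)\le\eps$.

Let $v\in T_xX$ and $w\in T_yX$ be unit vectors, with $\dist(x,y)\le\eps$. Let $w'$ be the parallel transport of $w$ to $x$, and put $\theta=|\det_\C(v,w')|$. On the vectors $(v,0),(Jv,0),(0,w),(0,Jw)$, the form $D\xi$ takes the values $-v,-Jv,w',Jw'$, up to $O(\eps)$. The matrix with these four columns has determinant $\theta^2$, and two of its singular values are $O(\theta)$. Hence $\mathrm{vol}(D\xi)$ takes the value
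$$\theta^2+O(\eps\theta+\eps^2)\ge\tfrac12\theta^2-M\eps^2 .$$
The curvature terms of $\Phi_\eps$ are $O(\eps^{-2})$.

Now evaluate $\Phi_\eps$ on the closed current $T\times[C]$. The area of $C$ in any $\eps$-ball is at most $M\eps^2$. Writing $C_\eps$ for the closed $\eps$-neighbourhood of $C$, we obtain
\begin{equation}\label{e:ang}
T\cdot C\ \ge\ \frac1{M\eps^4}\iint_{\dist(x,y)\le\eps/2}\theta^2\,d\mu(v)\,d\mathrm{area}_C(y)\ -\ M\mu(C_\eps),
\end{equation}
where $w$ is tangent to $C$ at $y$. Letting $\eps\to0$ shows that $\mu(C)>0$. It also follows that the double integral is $O(\eps^4)$.

Near a smooth point of $C$, write $C=\{\zeta=0\}$, with $\zeta$ a submersion to ${\mathbb R}^2$. Put $e(v)=|d\zeta(v)|+|d\zeta(Jv)|$. Let $x\in C_{\eps/4}$. The points $y\in C$ within distance $\eps/2$ of $x$ have total area at least $\eps^2/M$, and for each of them $e(v)\le M(\theta+\eps)$. So, in this neighbourhood,
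$$\int_{C_{\eps/4}}e^2\,d\mu\le M\eps^2 .$$
In particular, $\mu$-almost every vector based at a smooth point of $C$ is tangent to $C$.

Let $\chi_\eps=\chi(\zeta/\eps)$ be a cutoff equal to $1$ near $C$ and supported in $C_{\eps/4}$. Let $\eta$ be a $1$-form supported in our neighbourhood. By Cauchy--Schwarz,
$$|T(\chi_\eps d\eta)|=|T(d\chi_\eps\wedge\eta)|\le\frac M\eps\int_{C_{\eps/4}\setminus C}e\,d\mu\le M\mu(C_\eps\setminus C)^{1/2}\longrightarrow0 .$$
Thus the restriction ${\bf 1}_CT$ is a closed current of top dimension on the smooth part of $C$. That part is connected, so there ${\bf 1}_CT=\lambda[C]$ for a constant $\lambda$.

It remains to check that the finitely many singular points carry no mass. Take a chart at such a point $x$ in which $J(x)$ is standard, and let $\lambda_0$ be the radial primitive of $\omega_0$. Test $T$ on the exact form $d(\chi(|z|/\eps)\lambda_0)$. The term containing $d\chi$ is bounded, and is supported in a shrinking punctured ball. In the limit we get $\mu(\{x\})=0$.

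Hence ${\bf 1}_CT=\lambda[C]$ with $\lambda>0$, and we take $T'={\bf 1}_{X\setminus C}T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:NM}]
Suppose not. Let $b$ be the first non-taming class on the segment from $[\Omega]$ to $a$. Then $b^2>0$, $b\cdot[\Omega]>0$, and $b$ is positive on $J$-curves. As a limit of taming classes, $b$ is nonnegative on closed positive currents. By (A), it vanishes on a nonzero such current $T$.

For small $\eps>0$, the class $b-\eps[\Omega]$ is a positive combination of integral classes as in (B). So $b=\eps[\Omega]+\sum r_jC_j$, with $r_j>0$ and $J$-curves $C_j$. Since $b\cdot T=0$ and $[\Omega]\cdot T>0$, some $C_j$ has $T\cdot C_j<0$. Lemma \ref{l:siu} now gives
$$b\cdot T=\lambda\,b\cdot C_j+b\cdot T'>0,$$
which is a contradiction.
\end{proof}

\section{From almost complex structures to embeddings}\label{s:model}

\begin{proof}[Proof of Theorem \ref{t:model}]
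We introduce four spaces, in all of which $J\in\cJ$.
\begin{itemize}
\item $\cP$ consists of the pairs $(J,\varphi)$ with $\varphi\in\Emb(c)$ $J$-holomorphic.
\item $\cQ$ consists of the triples $(J,\varphi,\omega)$ with $\omega\in\Omega(J,\varphi)$.
\item $\cW$ consists of the pairs $(J,\psi)$, where $\psi$ is an $N$-tuple of flat charts and $(J,\psi(0))\in\cU(c)$.
\item $\cU^{fr}$ consists of the points $(J,p)\in\cU(c)$ together with a $J$-complex frame at each $p_i$.
\end{itemize}
By Lemma \ref{l:down}(1), there are natural maps
$$\Emb(c)\longleftarrow\cP\longrightarrow\cQ\longrightarrow\cW\longrightarrow\cU^{fr},$$
where the second is given by $\omega=\sigma$. We show that each is a weak equivalence.

{\em The first map.} The structures $J\in\cJ$ with prescribed values near the balls form a nonempty convex set. So partitions of unity provide the required lifts of families.

{\em The second map.} Given $(J,\varphi,\omega)\in\cQ$, the forms $\omega_t=(1-t)\sigma+t\omega$ all tame $J$. Moser's method, with primitives chosen by Hodge theory, gives an isotopy $g_t$ with $g_t^*\omega_t=\sigma$. The structure $g_t^*J$ is tamed both by $\sigma$ and by $g_t^*\omega$. Therefore $(g_t^*J,\,g_t^{-1}\varphi,\,g_t^*\omega)$ defines a deformation retraction of $\cQ$ onto $\cP$.

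{\em The third map.} Let $(J_s,\psi_s)$, $s\in D^j$, be a family in $\cW$, with a lift $(J_s,\varphi_s,\omega_s)$ over $\partial D^j$. By Proposition \ref{p:NM} and Lemma \ref{l:down}(2), for each $s$ we have $\Omega(J_s,\psi_s^t)\neq\emptyset$ when $t$ is small. By parts 1) and 3) of that lemma, and by compactness, one small value $t_0$ works for all $s$.

Consider the disc
$$(D^j\times\{t_0\})\ \cup\ (\partial D^j\times[t_0,1]).$$
Use the embeddings $\psi_s^{t_0}$ on its first part, and $\varphi_s^t$ on its second part. The corresponding sets $\Omega$ are nonempty and convex, and they have local sections. A partition of unity gives a section equal to $\omega_s$ at $t=1$. This is a disc in $\cQ$ extending the given lift. Its image in $\cW$ is homotopic to the original family, relative to the boundary, by rescaling the charts.

{\em The fourth map.} Chart germs with a prescribed $1$-jet form a convex set in exponential coordinates. So charts given over $\partial D^j$ extend over $D^j$ with the prescribed frames. Now apply Lemma \ref{l:flat}.

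All four maps preserve centres, and are equivariant for $PU(3)\times U(2)^N$. The space $\cU^{fr}$ is a principal $GL_2(\C)^N$-bundle over $\cU(c)$, and $U(2)\simeq GL_2(\C)$. Dividing by $U(2)^N$, we get weak equivalences
$$\cE(c)\longleftarrow\cP/U(2)^N\longrightarrow\cU(c). \qedhere$$
\end{proof}

Since $\cJ$ is contractible, the centre map is now identified with the inclusion $\cU(c)\subset\cZ$. Recall also that $\cC_N$ is the complement of submanifolds of codimension $4$ in $V^N$. So $\pi_1\cZ=0$ and $\pi_2\cZ=\Z^N$.

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{At most six balls}

We use the following facts, valid for every $J\in\cJ$ \cite{G,HLS,Si}. Two points lie on a unique $J$-line. Five points, no three of them collinear, lie on a unique $J$-conic, which is smooth. These curves depend smoothly on $J$ and on the points.

\begin{proof}[Proof of Theorem \ref{t:six}]
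For an obstructive curve, (\ref{e:adj}) and (\ref{e:neg}) give $S\ge3d-1$. Since $N\le6$, we also have $S^2\le6Q$. If $d\ge3$, it follows that
$$(3d-1)(3d-7)\le S(S-6)\le6(d-1)(d-2),$$
which is false. So by (\ref{e:neg}) an obstructive curve is a line through at least two of the points, or a smooth conic through at least five. This gives the stated description of $\cK(c)$.

Define the {\em type} of $(J,p)$ to be the set of its collinear triples, together with the information whether six of the points lie on a smooth conic. Then $\cU(c)$ is a union of types.

Let $B$ be a finite-dimensional linear slice through $J_{std}$ of the convex set $\cJ$. Let $Y_\tau\subset B\times\cC_N$ be the set of pairs of type $\tau$.

\smallskip\noindent{\em Claim. $Y_\tau$ is a submanifold, and is a smooth fibre bundle over $B$.}\smallskip

We use induction on $N$. Forgetting $p_N$ maps $Y_\tau$ to some $Y_{\tau'}$. Over $Y_{\tau'}$ consider the arrangement formed by all lines through two of the remaining marked points. Add the conic if there are five such points with no three collinear.

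Distinct lines meet once, and the conic meets each line exactly at its two marked points. So all intersections are transverse. No three curves meet at an unmarked point, because three such lines would require six marked points. Moreover $\tau'$ determines which lines meet at unmarked points.

After a real oriented blow-up of the marked points, we have a smooth family of compact surfaces with disjoint boundaries and only transverse double points. By isotopy extension, the family of arrangements is locally trivial over $Y_{\tau'}$. Specifying $\tau$ amounts to specifying the set of curves of the arrangement which contain $p_N$. Hence $Y_\tau\to Y_{\tau'}$ is a smooth fibre bundle, and the claim follows.

\smallskip
For $Y\subset B\times\cC_N$, write $Y^0$ for its slice at $J_{std}$. Since $B$ is contractible, each inclusion $Y_\tau^0\subset Y_\tau$ is a homotopy equivalence. Order the types in $\cU(c)$ by increasing number of collinear triples, putting the generic type before the conic type. The union $O$ of any initial segment is open, and its last member $Y$ is a closed submanifold of $O$, transverse to $O^0$.

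Thus $O$ is the homotopy pushout of $O\setminus Y$ and $Y$ along the normal sphere bundle of $Y$. Likewise $O^0$ is the homotopy pushout of $O^0\setminus Y^0$ and $Y^0$ along the restriction of that bundle. By induction, $O^0\subset O$ is a weak equivalence. Hence so is
$$\cK(c)\subset\cU(c)\cap(B\times\cC_N).$$
Since $\cU(c)$ is open, any disc in it with boundary in $\cK(c)$ can be moved, relative to the boundary, into such a slice. So $\cK(c)\subset\cU(c)$ is a weak equivalence, and Theorem \ref{t:model} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cubic}]
Take $N=6$ and $c_i=1/3$. The group $\Symp(V)$ is homotopy equivalent to $PU(3)$ \cite{G}, and it acts transitively on unparametrized packings. The stabilizer is weakly equivalent to the group of symplectomorphisms of $X$ preserving each exceptional divisor \cite{LP}, \cite[\S2.1]{AKP1}.

The classes $E_i$ have minimal area. So every tame structure on $X$ has a unique embedded holomorphic sphere in each of them. The space of configurations of disjoint symplectic spheres in these classes is therefore weakly contractible, and the stabilizer is weakly equivalent to $\Symp_h(X)$.

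Our equivalences are $PU(3)$-equivariant. Hence $B\Symp_h(X)$ is the homotopy quotient of $\cK(c)$ by $PU(3)\simeq PGL_3(\C)$. Now $\cK(c)$ is the space of six points in general position, and it is a principal $PGL_3(\C)$-bundle over $\cM$. Finally, $\cM$ is aspherical by \cite{ACT}.
\end{proof}

\subsection{Counting tori}

Throughout this subsection $N\ge10$, $\cU(c)\ne\emptyset$, $q\in\{1,3\}$, and
\begin{equation}\label{e:q}
q(c_1+\dots+c_9)+c_{10}\ge3q .
\end{equation}
For a flat pair, let $X'$ be the blow-up at $p_1,\dots,p_9$, and put $F=-K_{X'}$. Then $F$ is primitive and $F^2=0$. A {\em $q$-torus} is an embedded holomorphic torus in $X'$ of class $qF$ which passes through $p_{10}$. By (\ref{e:q}), it is obstructive. A flat pair has at most one $q$-torus, because $F^2=0$.

We shall use a formula for complements. Let $\Sigma\subset X'$ be an embedded holomorphic torus of class $F$. It blows down to a smooth symplectic cubic, and such a cubic is isotopic to a complex one \cite{Si}. So $\pi_1(X'\setminus\Sigma)$ is generated by a meridian. The meridian bounds a disc in the first exceptional divisor, so $X'\setminus\Sigma$ is simply connected.

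Suppose that a surface $C$ lies in a tubular neighbourhood $\Sigma\times D^2$, and that it is an unbranched triple cover of $\Sigma$. It then has a braid monodromy $\pi_1\Sigma\to B_3$. Van Kampen's theorem gives
\begin{equation}\label{e:vk}
\pi_1(X'\setminus C)=\big\langle x_1,x_2,x_3\ \big|\ x_1x_2x_3=1,\ \ \beta(x_i)=x_i\text{ for all monodromy braids }\beta\big\rangle .
\end{equation}

\begin{lem}\label{l:cpt}
Let $C_n$ be a sequence of $q$-tori in a compact generic family with at most three parameters. After passing to a subsequence, one of the following holds:\\
1) $C_n$ converges smoothly to a $q$-torus;\\
2) $q=3$, and all the groups $\pi_1(X'\setminus C_n)$ are cyclic.
\end{lem}

\begin{proof}
Pass to a Gromov limit. Let $C^j$ be the distinct curves in its image, and $g_j$ their geometric genera. Then $\sum g_j\le1$. By genericity, the index $2(F\cdot C^j+g_j-1)$ of each curve is at least $-2$.

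Suppose that $F\cdot C^j<0$. Then $g_j=1$ and $F\cdot C^j=-1$, so $(C^j)^2\ge-1$ by adjunction. In terms of the nine multiplicities, $S=3d+1$ and $Q\le d^2+1$. The inequality $S^2\le9Q$ gives $d\le1$, which contradicts $g_j=1$.

Since $F\cdot qF=0$, it follows that all $F\cdot C^j=0$. So each sphere among the $C^j$ has index $-2$, and a torus has index $0$. In the blow-up at $p_{10}$, a component through $p_{10}$ loses at least $2$ more. The total index must be at least $-3$.

Hence the image is a single curve $\Sigma$ of genus one. The limit map is an unbranched cover of $\Sigma$ with smooth domain, and its degree divides $q$. By adjunction $\Sigma$ is embedded. If the degree is $1$, we are in case 1).

Suppose that the degree is $3$, so that $[\Sigma]=F$. Let $\gamma$ generate the deck group of the cover $\hat\Sigma\to\Sigma$. We use a rescaling argument of the kind introduced in \cite{T2}. For large $n$, the torus $C_n$ is the graph of a section $s_n$ of the normal bundle of $\Sigma$, pulled back to $\hat\Sigma$, and $s_n\to0$ smoothly.

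The sections $s_n$ and $s_n\circ\gamma$ solve the same first order equation. Their difference $\eta_n=s_n\circ\gamma-s_n$ is nonzero, because $C_n$ is embedded. It solves a linear equation whose coefficients converge to those of the pulled-back normal Cauchy--Riemann operator of $\Sigma$. By elliptic estimates, a subsequence of $\eta_n/\|\eta_n\|_{L^2}$ converges in $C^1$ to a nonzero element $\eta$ of the kernel of that operator. Moreover
$$\eta+\eta\circ\gamma+\eta\circ\gamma^2=0 .$$

This relation shows that $\eta$ and $\eta\circ\gamma$ are linearly independent over ${\mathbb R}$. The normal bundle has degree zero, so by the similarity principle nonzero elements of the kernel have no zeros. Thus $\eta$ and $\eta\circ\gamma$ are independent at every point. Consequently, for large $n$, the three points of $C_n$ in each normal disc are not collinear.

The space of non-collinear unordered triples in a plane retracts onto the space of equilateral triangles centred at $0$. So the monodromy consists of powers of the braid $\delta$ given by rotation through $2\pi/3$. Since $C_n$ is connected, it contains a power prime to $3$. Modulo the relation $x_1x_2x_3=1$, the braid $\delta$ permutes the $x_i$ cyclically. So the group (\ref{e:vk}) is cyclic.
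\end{proof}

Call a $q$-torus $C$ {\em counted} if $q=1$, or if $\pi_1(X'\setminus C)$ is not cyclic. Let $G$ be a group. For a generic disc of flat pairs with boundary in $\cU(c)$, let $n_G\in\Z/2$ be the parity of the number of counted tori with $\pi_1(X'\setminus C)\cong G$.

\begin{lem}\label{l:count}
Each $n_G$ defines a homomorphism $\pi_2(\cZ,\cU(c))\to\Z/2$. On a given class, only finitely many of them are nonzero. If some flat pair has a counted torus with complement group $G$, then there is a class on which $n_G=1$ and all the other counts vanish.
\end{lem}

\begin{proof}
The strict transform of a $q$-torus in the blow-up at $p_{10}$ has index $-2$. The complement group is locally constant on the moduli space. By Lemma \ref{l:cpt}, the counted tori in a generic disc form a finite set. In a generic homotopy of discs they form a compact $1$-manifold, whose boundary lies over the two ends. Discs and homotopies can be made flat and generic, by Lemma \ref{l:flat}. So $n_G$ is well defined, and it is clearly additive.

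Let $C$ be a counted torus. Its strict transform has normal bundle of degree $-1$. The normal operator is therefore injective, with a $2$-dimensional cokernel. Two variations of $J$, supported away from the centres, span this cokernel. They give a two-parameter family in which $C$ is a regular solution. This solution persists, at some parameter $s_0$, when the family is made generic.

By Lemma \ref{l:codim}(1), only countably many parameters of the generic family lie outside $\cU(c)$. Choose a small disc about $s_0$ whose boundary avoids them, and which contains no other counted torus. By Corollary \ref{c:gen}, $\cU(c)$ is path connected. Joining the disc to the base point inside $\cU(c)$ gives the required class.
\end{proof}

\subsection{The exact connectivity}

\begin{proof}[Proof of Theorem \ref{t:conn}]
By Theorem \ref{t:model}, $\cU(c)\ne\emptyset$. Any two points lie on a line, so $k\ge3$. The lower bounds on the connectivity now follow from Lemma \ref{l:codim} and Corollary \ref{c:gen}.

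Consider case 1). Let $\Delta\subset\cZ$ be the set where $p_1,\dots,p_k$ are collinear. It is disjoint from $\cU(c)$. Over any finite-dimensional family of structures $J$, it is a closed submanifold of codimension $2k-4$. So the mod $2$ intersection number with $\Delta$ is defined on $\pi_{2k-4}(\cZ,\cU(c))$.

Take a small $(2k-4)$-disc in $\{J_{std}\}\times\cC_N$ which meets $\Delta$ once, transversally. After a small perturbation its boundary is generic, and so lies in $\cU(c)$ by Corollary \ref{c:gen}. Hence $\pi_{2k-4}(\cZ,\cU(c))\ne0$.

Consider case 2). If $N\le9$, then $k=3$, and the same argument shows that $\pi_2(\cZ,\cU(c))\ne0$. If $N\ge10$, then (\ref{e:q}) holds with $q=1$. A smooth cubic through $p_1,\dots,p_{10}$ gives a counted torus, and Lemma \ref{l:count} yields the same conclusion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:equal}]
Here $k=\lceil1/c\rceil$. If $N\le9$ and $Nc\ge3$, then $k=3$, and the two cases of Theorem \ref{t:conn} give the same answer. If $N\ge10$, case 2) means that $c\ge3/10$. Together with $Nc^2<1$, this forces $N\le11$.

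If $N=9$ or $N\ge12$, then $k\ge4$ and $c_1+\dots+c_{10}<3$. So the centre map is $3$-connected; this includes the case $k=\infty$, by Lemma \ref{l:codim}. Finally, the boundary map $\pi_2\cE\to\pi_1U(2)^N$ is multiplication by $3$, the degree of the first Chern class of $V$.
\end{proof}

\subsection{Ten or more balls}

Let $b_1,b_2$ be the standard generators of $B_3$. For a prime $\ell>3$, put $\beta_\ell=(b_1b_2^{-1})^\ell$. This braid permutes the three strands cyclically. Define
$$G_\ell=\langle x_1,x_2,x_3\mid x_1x_2x_3=1,\ \beta_\ell(x_i)=x_i\rangle .$$

\begin{lem}\label{l:groups}
The groups $G_\ell$ are non-cyclic and pairwise non-isomorphic.
\end{lem}

\begin{proof}
Let $\zeta=e^{2\pi i/3}$. For a prime $\ell'>3$, let $A_{\ell'}$ be the non-abelian group of maps $z\mapsto\zeta^jz+b$ of the ring $\Z[\zeta]/(\ell')$. We show that $G_\ell$ surjects onto $A_{\ell'}$ if and only if $\ell=\ell'$.

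The $x_i$ are conjugate in $G_\ell$. So a surjection sends them to maps with a common multiplier different from $1$. After complex conjugation we may assume that this multiplier is $\zeta$. Since $1-\zeta$ is a unit, the images are rotations $z\mapsto\zeta(z-a_i)+a_i$. The relation $x_1x_2x_3=1$ reads $a_1+\zeta a_2+\zeta^2a_3=0$, that is,
$$(a_1,a_2,a_3)=(a,\ a+u,\ a-\zeta^2u).$$
The generator $b_i$ acts on triples by $(x_i,x_{i+1})\mapsto(x_ix_{i+1}x_i^{-1},x_i)$. In these coordinates,
$$b_1:(a,u)\mapsto(a+\zeta u,-\zeta u),\qquad b_2:(a,u)\mapsto(a,-\zeta u).$$
Applying $b_1$ and then $b_2^{-1}$ gives $(a+\zeta u,u)$. So the remaining relations hold exactly when $\ell u=0$.

If $\ell\ne\ell'$, this forces $u=0$, and the image is cyclic. If $\ell=\ell'$, take $u=1$. The image then contains the translation by the unit $1-\zeta$, together with its conjugates. So it is all of $A_\ell$.
\end{proof}

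\begin{proof}[Proof of Theorem \ref{t:ten}]
The hypothesis is (\ref{e:q}) with $q=3$. We first realize each $G_\ell$ by a counted torus.

Let $p_1,\dots,p_9$ be the base points of a general pencil of cubics. Then $X'$ is an elliptic surface. Choose a smooth fibre $\Sigma$. Trivialize a neighbourhood of it as $\Sigma\times D^2$, so that the fibres are the sets $\Sigma\times\{w\}$ and the exceptional divisors are the sets $\{z_i\}\times D^2$. Choose an essential closed annulus $R\subset\Sigma$ which misses the $z_i$.

Over $\Sigma\setminus R$, take three fibres. Join them across $R$ by the product of the braid $\beta_\ell$ with the core circle of $R$. The result is a connected embedded torus $C$ of class $3F$, and by (\ref{e:vk}) its complement has fundamental group $G_\ell$.

Shrink $C$ in the $D^2$ direction. Its part over $R$ becomes $C^1$-close to $\Sigma$, and hence $\sigma$-symplectic. The rest of $C$ is holomorphic. So $C$ is holomorphic for some $J\in\cJ$ which differs from $J_{std}$ only near the part of $C$ over $R$. Choose $p_{10}\in C$ and $p_{11},\dots,p_N\notin C$ in the region where $J=J_{std}$. The pair $(J,p)$ is flat, and $C$ is a counted $3$-torus.

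By Lemmas \ref{l:count} and \ref{l:groups}, the counts $n_{G_\ell}$ define a surjection
$$\pi_2(\cZ,\cU(c))\longrightarrow\bigoplus_\ell\Z/2 .$$
Consider the exact sequence
$$\Z^N=\pi_2\cZ\longrightarrow\pi_2(\cZ,\cU(c))\longrightarrow\pi_1\cU(c)\longrightarrow1 .$$
It shows that $\pi_1\cU(c)$ surjects onto the quotient of $\bigoplus_\ell\Z/2$ by a finite subgroup. That quotient is again isomorphic to $\bigoplus_1^\infty\Z/2$. By Theorem \ref{t:model}, $\pi_1\cU(c)\cong\pi_1\cE(c)$. Finally, $\pi_1\Emb(c)$ surjects onto $\pi_1\cE(c)$, because $U(2)^N$ is connected.
\end{proof}

\section{Remarks}

The inclusion $\cK(c)\subset\cU(c)$ is always a weak equivalence for $N\le6$. For each $N\ge10$, it fails to be one on a nonempty open set of capacities. We do not know whether it is always a weak equivalence for $N=7,8,9$.

The proof of Theorem \ref{t:six} breaks down at a definite place. With six marked points, three of the connecting lines may become concurrent. The map which forgets a seventh point is then no longer a fibration on strata. Theorem \ref{t:model} reduces the remaining cases to a question about pseudo-holomorphic plane curves. A positive answer for $N=7,8$ would extend Corollary \ref{c:cubic} to the del Pezzo surfaces of degrees $2$ and $1$.

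\begin{thebibliography}{AKP2}\small
\bibitem[ACT]{ACT} D. Allcock, J. Carlson, D. Toledo, Orthogonal complex hyperbolic arrangements, Contemp. Math. 312 (2002).
\bibitem[AKP1]{AKP1} S. Anjos, J. K\k{e}dra, M. Pinsonnault, Embeddings of symplectic balls into the complex projective plane, arXiv:2307.00556.
\bibitem[AKP2]{AKP2} S. Anjos, J. K\k{e}dra, M. Pinsonnault, Embedding more than 8 symplectic balls in $\CP^2$, arXiv:2605.24161.
\bibitem[ADK]{ADK} D. Auroux, S. Donaldson, L. Katzarkov, Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves, Math. Ann. 326 (2003).
\bibitem[Bi]{Bi} P. Biran, Connectedness of spaces of symplectic embeddings, Internat. Math. Res. Notices (1996).
\bibitem[Bu]{Bu} N. Buchdahl, On compact K\"ahler surfaces, Ann. Inst. Fourier 49 (1999).
\bibitem[El]{El} F. Elkhadhra, Poincar\'e--Lelong formula, $J$-analytic subsets and Lelong numbers of currents on almost complex manifolds, Bull. Sci. Math. 138 (2014).
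\bibitem[EP]{EP} T. Etg\"u, B. D. Park, Non-isotopic symplectic tori in the same homology class, arXiv:math/0212356.
\bibitem[Ev]{Ev} J. Evans, Symplectic mapping class groups of some Stein and rational surfaces, J. Symplectic Geom. 9 (2011).
\bibitem[FS]{FS} R. Fintushel, R. Stern, Symplectic surfaces in a given homology class, J. Differential Geom. 52 (1999).
\bibitem[G]{G} M. Gromov, Pseudo holomorphic curves in symplectic manifolds, Invent. Math. 82 (1985).
\bibitem[HLS]{HLS} H. Hofer, V. Lizan, J.-C. Sikorav, On genericity for holomorphic curves in four-dimensional almost-complex manifolds, J. Geom. Anal. 7 (1997).
\bibitem[IS]{IS} S. Ivashkovich, V. Shevchishin, Gromov compactness theorem for $J$-complex curves with boundary, Internat. Math. Res. Notices (2000).
\bibitem[LP]{LP} F. Lalonde, M. Pinsonnault, The topology of the space of symplectic balls in rational 4-manifolds, Duke Math. J. 122 (2004).
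\bibitem[La]{La} A. Lamari, Le c\^one k\"ahl\'erien d'une surface, J. Math. Pures Appl. 78 (1999).
\bibitem[LLW]{LLW} J. Li, T.-J. Li, W. Wu, Symplectic Torelli groups of rational surfaces, arXiv:2212.01873.
\bibitem[LL]{LL} T.-J. Li, A.-K. Liu, The equivalence between SW and Gr in the case where $b^+=1$, Internat. Math. Res. Notices (2001).
\bibitem[MQ]{MQ} V. Mathai, D. Quillen, Superconnections, Thom classes, and equivariant differential forms, Topology 25 (1986).
\bibitem[M1]{M1} D. McDuff, From symplectic deformation to isotopy, in: Topics in Symplectic 4-Manifolds, International Press, 1998.
\bibitem[M2]{M2} D. McDuff, Almost complex structures on $S^2\times S^2$, Duke Math. J. 101 (2000).
\bibitem[MP]{MP} D. McDuff, L. Polterovich, Symplectic packings and algebraic geometry, Invent. Math. 115 (1994).
\bibitem[MS]{MS} D. McDuff, D. Salamon, $J$-holomorphic Curves and Symplectic Topology, 2nd ed., AMS, 2012.
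\bibitem[OA]{OA} OpenAI, Taming implies compatibility on four-manifolds, preprint, 2026, github.com/openai/math.
\bibitem[P]{P} M. Pinsonnault, Symplectomorphism groups and embeddings of balls into rational ruled 4-manifolds, Compos. Math. 144 (2008).
\bibitem[SS]{SS} V. Shevchishin, G. Smirnov, Elliptic diffeomorphisms of symplectic 4-manifolds, arXiv:1708.01518.
\bibitem[Si]{Si} J.-C. Sikorav, The gluing construction for normally generic $J$-holomorphic curves, Fields Inst. Commun. 35 (2003).
\bibitem[Su]{Su} D. Sullivan, Cycles for the dynamical study of foliated manifolds and complex manifolds, Invent. Math. 36 (1976).
\bibitem[T1]{T1} C. Taubes, Seiberg Witten and Gromov Invariants for Symplectic 4-Manifolds, International Press, 2000.
\bibitem[T2]{T2} C. Taubes, Counting pseudo-holomorphic submanifolds in dimension 4, J. Differential Geom. 44 (1996).
\bibitem[W]{W} C. Wendl, Lectures on holomorphic curves in symplectic and contact geometry, arXiv:1011.1690.
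\bibitem[Z]{Z} W. Zhang, The curve cone of almost complex 4-manifolds, Proc. London Math. Soc. 115 (2017).
\end{thebibliography}

\end{document}
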